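\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\modp}{{\rm mod}(p)}
\newcommand{\spt}{\mathrm{spt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sing}{\mathrm{Sing}}
\newcommand{\reg}{\mathrm{Reg}}
\newcommand{\eps}{\varepsilon}

\title[The exceptional set modulo $p$]{Area minimizing hypersurfaces modulo $p$: the exceptional set of the free boundary}
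\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For odd $p$, the singular set of an $m$-dimensional area minimizing hypersurface $\modp$ is known to be a classical free boundary outside a closed $(m-2)$-rectifiable set $\cS$. We show that $\cS$ is $(m-3)$-rectifiable, with locally finite measure, away from the closure of the junctions of four or more sheets. For surfaces in three-manifolds we prove that all tangent cones are unique. We also prove that $\cS$ is empty for every homological minimizer, for an open and dense set of metrics on any closed oriented three-manifold. Thus Taylor's description of minimizers modulo $3$ has a generic counterpart for every odd modulus. Whether $\cS$ always has codimension three remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $p\geq 3$ is an odd integer, and the terminology on currents $\modp$ is that of \cite{DLHMS,DLHMSS}. By a \emph{minimizer} we mean an $m$-dimensional representative $T$ which is area minimizing $\modp$ and has no boundary $\modp$ in an open subset $\Omega$ of an $(m+1)$-dimensional manifold $\Sigma$, where $m\geq 2$. Unless we specify a smooth Riemannian manifold, $\Sigma$ is a $C^2$ submanifold of Euclidean space.

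\begin{definition}
A point of $\sing(T)$ is \emph{classical of order $N$} if, near it, $T$ consists of $N\geq3$ distinct $C^{1,\alpha}$ hypersurfaces meeting along a common boundary. They are required to induce the same orientation on this boundary and to have multiplicities smaller than $p/2$ with sum $p$. We denote by $\cS(T)$ the set of singular points which are not classical, and by $\cQ(T)$ the closure in $\Omega$ of the set of classical points of order at least four.
\end{definition}

\subsection{Structural results}
De Lellis, Hirsch, Marchese, Spolaor and Stuvard proved in \cite[Theorem 1.3]{DLHMSS} that the relatively closed set $\cS(T)$ is countably $(m-2)$-rectifiable and has locally finite $\Ha^{m-2}$ measure. Minter and Wickramasekera \cite{MW} derived the dimension bound from the theory of stable varifolds. Later work carried the codimension two bound to even moduli \cite{even,Sko} and, in a weaker form, to higher codimension \cite{DLMS}.

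For $p=3$ the exponent $m-2$ can be replaced by $m-3$, by Taylor's theorem \cite{Taylor} together with \cite{Simon93,NV}. To our knowledge no such improvement is available for any odd $p\geq5$. What is missing is a classification of the minimizing cones with $m-2$ directions of invariance, a point raised in \cite{DLMS}. Minter and Stanbury \cite{MS} obtained a codimension three bound when all classical singularities are immersed, but for odd $p$ no classical singularity is immersed.

Our first result locates the part of $\cS(T)$ which can have dimension $m-2$.

\begin{theorem}\label{t:triple}
Let $T$ be a minimizer. Then $\cS(T)\setminus\cQ(T)$ is empty if $m=2$. If $m\geq3$, it is countably $(m-3)$-rectifiable and has locally finite $\Ha^{m-3}$ measure in $\Omega\setminus \cQ(T)$.
\end{theorem}

For $p=3$ the set $\cQ(T)$ is empty and we recover the known bound. Our main result makes no restriction on the order of the junctions.

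\begin{theorem}\label{t:generic}
Let $M$ be a closed oriented smooth three-manifold. There is an open and dense set of smooth metrics on $M$, in the $C^\infty$ topology, with the following property. If $T$ has least mass in a class of $H_2(M;\Z_p)$, then $\cS(T)=\emptyset$. In particular $\sing(T)$ is a finite union of disjoint smooth closed curves, along each of which smooth minimal surfaces meet transversally.
\end{theorem}

For integral currents, generic regularity in the first singular dimension is due to Smale \cite{Smale}. His argument rests on the ordering of minimizing hypersurfaces, which is lost modulo $p$. Our proof is closer to the work of Wang \cite{Wang}, Li and Wang \cite{LW}, and Carlotto, Li and Wang \cite{CLW} on isolated singularities with smooth links. From them we take the idea that a Jacobi field of slow growth, other than a translation, prevents a singularity from persisting. Here the links are singular, the sheets have multiplicities and may split, and the Jacobi field comes from Euler's formula.

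Both theorems fall short of the following statement, which we do not prove for any $p\geq5$.

\begin{conjecture}\label{c:conj}
Every two-dimensional area minimizing cone $\modp$ in $\R^3$ is invariant along a line.
\end{conjecture}

If it holds, the proof of Theorem \ref{t:triple} applies to the whole of $\cS(T)$. If it fails, the bound $m-2$ is attained by a product.

\subsection{Uniqueness of tangent cones}
The proof of Theorem \ref{t:generic} requires a description of the exceptional points which is valid for every metric.

\begin{theorem}\label{t:unique}
Let $T$ be a minimizer in a smooth Riemannian three-manifold and let $x\in\cS(T)$. Then $T$ has a unique tangent cone at $x$. Its support is the union of the normal cones of the edges of a convex polytope, all of whose faces have perimeter $p$. Near $x$ the singular set consists of $C^1$ arcs issuing from $x$, one for each face. Their number is even and at least ten.
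\end{theorem}

Uniqueness at classical points was proved in \cite{DLHMSS}. Hence, for $m=2$, tangent cones are unique everywhere and $\sing(T)$ is a locally finite graph.

\subsection{Plan of the paper and description of the strategy}
Section \ref{s:prelim} lists the results we quote. In Section \ref{s:cones} we associate a convex polytope with each hypothetical counterexample to Conjecture \ref{c:conj}. The orientation of the current forces every vertex to have even degree, and this has two consequences. First, if all faces are triangles, there is a better competitor. Second, for any such polytope the sheets of the cone can be translated in a compatible way which is not a translation of the whole cone. In two dimensions this deformation can be cut off at arbitrarily small cost.

In Section \ref{s:unique} we prove uniqueness of tangent cones, uniformly along sequences of minimizers, by the method of Simon \cite{Simon83}. Only the finite dimensional {\L}ojasiewicz inequality is needed. Section \ref{s:linear} treats the linearized problem.

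Section \ref{s:persist} is the core of the paper. We assume that the exceptional points survive all small changes of the metric, and we perturb the metric very close to one of them. Persistence implies that the least mass drops by at most a fixed multiple of the square of the perturbation. The cheap deformation lowers it by an arbitrarily large multiple, which is a contradiction. The theorems are deduced in Section \ref{s:proofs}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
We write $\|T\|$ for the mass measure, $\Theta_T$ for the density, and $T_{x,r}$ for the rescaling of $\bB_r(x)$ to unit size. In a Riemannian manifold, rescalings are taken in normal coordinates. The notation $T_k\to T$ means convergence as varifolds, with the ambient manifolds converging as well. For $a,b\in\Z_p$ we let $d(a,b)$ be the distance of $a-b$ from $p\Z$. Constants $C$ may change from line to line.

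\subsection{Known results}
Minimizers with locally bounded mass converge to a minimizer, up to subsequences, and the density is upper semicontinuous along such sequences. Tangent cones are minimizers, and so are the cross sections of cylindrical minimizing cones. For these facts see \cite[Proposition 5.2, Corollary 7.3, Lemma 8.5]{DLHMS}. We also use the following statement.

\begin{theorem}\label{t:known}
\begin{itemize}
\item[(i)] A flat minimizing cone has multiplicity less than $p/2$. A minimizing cone with $(m-1)$-dimensional spine is a \emph{book}: it consists of at least three half-hyperplanes, which induce the same orientation on the spine and have multiplicities $\kappa_i<p/2$. Moreover $\sum\kappa_i=p$, and the oriented unit normals satisfy $\sum \kappa_i\nu_i=0$.
\item[(ii)] A point of $\spt(T)$ lies outside $\cS(T)$ if and only if one of its tangent cones is flat or a book.
\item[(iii)] Let $T_k\to T$ be minimizers and $x\in\spt(T)\setminus\cS(T)$. There is a neighborhood of $x$ in which, for large $k$, $\cS(T_k)$ is empty and the following holds. If $x$ is regular with multiplicity $\kappa$, then $T_k$ is a sum of $\kappa$ ordered graphs. If $x$ is classical, then $T_k$ is a sum of $p$ sheets with a common boundary. Two sheets either coincide or have disjoint interiors. The sheets converge in $C^1$, up to their boundary, to those of $T$ listed with multiplicity. If the ambient metrics converge smoothly, so do the sheets.
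\end{itemize}
\end{theorem}

Part (i) is \cite[Proposition 3.5]{DLHMSS}. Parts (ii) and (iii) follow from the $\eps$-regularity theorems near planes \cite{White} and near books \cite[Theorem 1.10 and Section 13]{DLHMSS}; see also \cite[Theorems B and C]{MW}. These give uniform $C^{1,\alpha}$ bounds. Smooth convergence then follows from Schauder estimates, because after a hodograph transform the sheets solve an elliptic system with complementing boundary conditions \cite{KNS,Krummel}. The complementing condition only requires that the sheets are not all tangent to one hyperplane.

Finally we recall the theorem of Naber and Valtorta \cite{NV} for varifolds with bounded mean curvature. Let $E$ be a compact subset of $\spt(T)\cap\Omega$ and let $\eta,r_0>0$. Suppose that, for all $x\in E$ and $r<r_0$, the varifold of $T_{x,r}$ has distance at least $\eta$ in $\bB_1$ from every cone with $j+1$ directions of invariance. Then $E$ is countably $j$-rectifiable and $\Ha^j(E)<\infty$.

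\section{Tangent cones}\label{s:cones}

\begin{definition}
A \emph{pointed cone} is a two-dimensional area minimizing cone $\modp$ in $\R^3$ with trivial spine.
\end{definition}

The correspondence between balanced networks and polytopes used below is classical.

\begin{proposition}\label{p:polytope}
For each pointed cone $\bC$ there is a three-dimensional convex polytope $P$ with the following properties.
\begin{itemize}
\item[(i)] $\bC$ is the sum, over the edges $e$ of $P$, of the normal cones $W_e$. The multiplicity $m_e$ of the wedge $W_e$ is the length of $e$. The singular rays of $\bC$ are the normal rays of the faces.
\item[(ii)] Every face has perimeter $p$ and every edge is shorter than $p/2$. Direct each edge $e$ along the oriented unit normal $\nu_e$ of $W_e$. Then the boundary of every face is a directed cycle.
\item[(iii)] Every vertex has even degree, and the number of faces is even.
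\item[(iv)] $\Theta_{\bC}(0)>p/2$.
\end{itemize}
\end{proposition}

\begin{proof}
Away from the origin every tangent cone to $\bC$ is invariant along a line. By Theorem \ref{t:known}, the link of $\bC$ is thus a finite geodesic network, and $\bC$ is a book near each point of a singular ray.

Assign a vector $v_U$ to each component $U$ of $\R^3\setminus\spt(\bC)$ by the following rule: on crossing a sheet of multiplicity $\kappa$ in the direction of its unit normal $\nu$, add $\kappa\nu$. The rule is consistent, because $\R^3\setminus\{0\}$ is simply connected and $\sum\kappa_i\nu_i=0$ around each ray. The function $h$ which equals $v_U\cdot x$ on $U$ is continuous and piecewise linear, and it has a convex crease along every sheet. Hence $h$ is convex, and it is the support function of $P={\rm conv}\{v_U\}$. This gives (i). If $P$ were contained in a plane, $\bC$ would be invariant along the normal line.

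Assertion (ii) is Theorem \ref{t:known}(i) at each ray. It implies that the edges at a vertex are alternately incoming and outgoing, so the degree is even. Call a face positive or negative according to the orientation of its boundary cycle. Each edge belongs to one face of each sign, so there are $p^{-1}\sum_e m_e$ faces of each sign. Finally, the density on a singular ray is $p/2$. If it were also $p/2$ at the origin, the monotonicity formula would make $\bC$ invariant along that ray.
\end{proof}

\subsection{A competitor}
The next lemma computes the mass of a competitor by means of piecewise constant vector fields, as in the paired calibrations of Lawlor and Morgan \cite{LM}.

\begin{lemma}\label{l:flip}
The polytope of a pointed cone has no vertex of degree four which belongs only to triangular faces.
\end{lemma}

\begin{proof}
By Proposition \ref{p:polytope}(ii) we can label the vertices by elements $u(v)\in\Z_p$ so that $u(w)-u(v)=m_e$ along each directed edge $e$ from $v$ to $w$. Define functions $u\colon\R^3\to\Z_p$ and $y\colon\R^3\to\R^3$ by giving them the values $u(v)$ and $v$ on the normal cone of $v$. Up to sign, $\bC$ is the boundary $\modp$ of the top dimensional chain with multiplicity $u$. Moreover ${\rm div}\,y=\|\bC\|$.

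Suppose that $v$ is a vertex as in the statement. Let $w_1,\dots,w_4$ be its neighbors in cyclic order, with the edges $vw_1$ and $vw_3$ outgoing. Then $u(w_1)-u(w_3)\equiv|w_1-v|-|w_3-v|$. These two edges are not parallel, so
\begin{equation}\label{e:cheap}
d(u(w_1),u(w_3))<|w_1-w_3|,\qquad\text{and likewise}\quad d(u(w_2),u(w_4))<|w_2-w_4|.
\end{equation}
On the other hand $w_iw_{i+1}$ is an edge of $P$, so $d(u(w_i),u(w_{i+1}))=|w_i-w_{i+1}|$.

Set $\ell_i(x)=(v-w_i)\cdot x$. The normal cone of $v$ is $U=\{\min_i\ell_i\geq0\}$. For large $R$, let $\lambda(x)$ equal $1$ on $\bB_R$, equal $2-\log|x|/\log R$ on $\bB_{R^2}\setminus\bB_R$, and vanish elsewhere. Divide $U$ into the sets
\[
U_0=\{\min_j\ell_j\geq\lambda\},\qquad U_i=\{0\le\ell_i=\min_j\ell_j<\lambda\}\quad(1\le i\le4).
\]
Define $u'$ and $y'$ by changing the values of $u$ and $y$ on $U_i$ to $u(w_i)$ and $w_i$, for $1\le i\le4$. Inside $\bB_{R^2}$ this erases the four walls of $U$. The function $u'$ defines a competitor $T'$ for $\bC$. Since $y'-y$ has compact support, its divergence has integral zero. Hence, in any ball $B$ containing $\overline{\bB}_{R^2}$,
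\begin{equation}\label{e:defect}
\|T'\|(B)-\|\bC\|(B)=\int \big[d(u'_+,u'_-)-(y'_+-y'_-)\cdot n\big]\,d\Ha^2 .
\end{equation}
The integral is over the interfaces of $y'$, and $n$ points to the side marked $+$.

The integrand vanishes on the unchanged wedges and on the interfaces between $U_i$ and $U_{i+1}$. Between $U_0$ and $U_i$ the normal is parallel to $v-w_i-\nabla\lambda$. The integrand there is at most $C|\nabla\lambda|^2$, which contributes at most $C/\log R$ in total. By \eqref{e:cheap}, the integrand is a negative constant between $U_1$ and $U_3$, and also between $U_2$ and $U_4$.

The edges at $v$ span a cone over a convex quadrilateral. Hence $x\mapsto(\ell_1,\dots,\ell_4)$ maps $\R^3$ onto a hyperplane
\[
\alpha_1\ell_1+\alpha_3\ell_3=\alpha_2\ell_2+\alpha_4\ell_4,\qquad \alpha_i>0.
\]
If $\alpha_1+\alpha_3>\alpha_2+\alpha_4$, there are points arbitrarily close to the origin where $0<\ell_1=\ell_3<\min\{\ell_2,\ell_4\}$. Then $U_1$ and $U_3$ share an interface whose area is bounded below independently of $R$. So \eqref{e:defect} is negative for large $R$, which contradicts minimality. The opposite inequality is symmetric.

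In the case of equality, $w_1w_2w_3w_4$ is a convex planar quadrilateral, and $U_1,\dots,U_4$ meet along the segment $\{0<\ell_1=\dots=\ell_4<1\}$. The sides of the quadrilateral are directed as $w_1\to w_2\leftarrow w_3\to w_4\leftarrow w_1$. Near a point of the segment, $T'$ therefore consists of four half-planes with alternating orientations. By Theorem \ref{t:known}(i) this cone is not minimizing. A further modification in a small ball lowers the mass by an amount independent of $R$, and we reach the same contradiction.
\end{proof}

\begin{proposition}\label{p:faces}
The polytope of a pointed cone has at least eight triangular faces and at least two faces which are not triangles.
\end{proposition}

\begin{proof}
Let $n_0,n_1,n_2$ be the numbers of vertices, edges and faces, and let $|F|$ be the number of sides of a face $F$. All degrees are at least four, so $n_1\geq2n_0$. Euler's formula gives
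\[
\sum_F(4-|F|)=8+2n_1-4n_0\geq8,\qquad \sum_v(6-\deg v)=12+2\sum_F(|F|-3).
\]
The first relation yields eight triangles. Since all degrees are even, the second yields at least $6+\sum_F(|F|-3)$ vertices of degree four. If at most one face were not a triangle, one of these vertices would belong only to triangles. This contradicts Lemma \ref{l:flip}.
\end{proof}

\begin{remark}
When a face at $v$ is not a triangle, the corresponding interface between $U_i$ and $U_{i+1}$ is a long strip on which the integrand of \eqref{e:defect} is positive. This is why the argument does not prove Conjecture \ref{c:conj}.
\end{remark}

\subsection{A cheap deformation}
The dimension count in the next proof is the one behind Smilansky's criterion for the decomposability of polytopes \cite{Smilansky}.

\begin{proposition}\label{p:soft}
Let $\bC$ be a pointed cone. There are real numbers $c_e$, one for each edge of its polytope, with the following properties.
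\begin{itemize}
\item[(i)] There is no $Z\in\R^3$ such that $c_e=Z\cdot\nu_e$ for all $e$.
\item[(ii)] For every $\eps>0$ there is $Y\in C_c^\infty(\R^3\setminus\{0\};\R^3)$ such that $Y\cdot\nu_e=c_e$ on $W_e\cap(\bB_2\setminus\bB_{1/2})$ for all $e$, and the second derivative at $s=0$ of the mass of $({\rm id}+sY)_\sharp\bC$ is at most $\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider the real functions on the vertices of $P$ whose restriction to the vertices of each face is affine. A face $F$ imposes $|F|-3$ linear conditions. So these functions form a space of dimension at least
\[
n_0-(2n_1-3n_2)=6+n_1-2n_0\geq6.
\]
The affine functions on $\R^3$ account for four dimensions. Pick a function $c$ in this space which is not affine, and set $c_e=(c(w)-c(v))/m_e$ for the edge $e$ directed from $v$ to $w$. If (i) failed, $c(v)-Z\cdot v$ would be constant. Moreover, for each face $F$ there is a vector $X_F$ with $X_F\cdot\nu_e=c_e$ for all $e\subset F$.

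Choose smooth $0$-homogeneous functions $\xi_F$ with sum $1$ on $\spt(\bC)\setminus\{0\}$, such that $\xi_F$ vanishes on $W_e$ for $e\not\subset F$ and near the rays of the other faces. Set
\[
Y(x)=\zeta(|x|)\sum_F\xi_F(x)X_F,
\]
where $\zeta\in C_c^\infty(0,\infty)$ equals $1$ on $[1/2,2]$. On $W_e$ we have $Y\cdot\nu_e=c_e\zeta$. If $Y^1,Y^2$ are the components of $Y$ tangent to $W_e$, the second derivative of the area of this wedge is
\[
\int_{W_e}c_e^2|\nabla\zeta|^2+2\int_{W_e}dY^1\wedge dY^2 .
\]
The last term is the integral of $Y^1dY^2-Y^2dY^1$ over the two boundary rays. It vanishes, because $Y$ is a multiple of a fixed vector along each ray. The total is thus $C\int_0^\infty\zeta'(r)^2\,r\,dr$, which a logarithmic cut-off makes as small as we wish.
\end{proof}

\section{Convergence to the tangent cone}\label{s:unique}

In this section and the next two, $m=2$ and all metrics are smooth. By Theorem \ref{t:known} and Proposition \ref{p:polytope}, $\cS(T)=\{\Theta_T>p/2\}$, and every tangent cone at a point of this set is pointed.

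\begin{proposition}\label{p:uniform}
\begin{itemize}
\item[(i)] The vertex densities of pointed cones take only finitely many values in each bounded interval.
\item[(ii)] Let $T_k\to T$ be minimizers for metrics $g_k\to g$. Let $x_k\to x\in\cS(T)$, and assume $\Theta_{T_k}(x_k)=\Theta_T(x)$. Then $T$ has a unique tangent cone $\bC$ at $x$, and $(T_k)_{x_k,r_k}\to\bC$ for every sequence $r_k\to0$.
\end{itemize}
\end{proposition}

By Theorem \ref{t:known}(iii), in case (ii) there is a fixed ball around $x$ in which $x_k$ is the only point of $\cS(T_k)$, for all large $k$.

\begin{proof}
\emph{Step one: the length of networks.} Let $\bC$ be a pointed cone, and let $q^0=(q_F^0)_F$ be the points where its singular rays meet $\mathbb S^2$. For $q=(q_F)_F$ near $q^0$ set
\[
L(q)=\sum_{e=F\cap F'}m_e\,\dist_{\mathbb S^2}(q_F,q_{F'}).
\]
Each wedge has angle in $(0,\pi)$, so $L$ is real analytic. The point $q^0$ is critical, and $L(q^0)=2\pi\Theta_{\bC}(0)$. The {\L}ojasiewicz inequality gives $\beta\in(0,1]$ such that, near $q^0$,
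\begin{equation}\label{e:loj}
|L(q)-L(q^0)|\leq C|\nabla L(q)|^{1+\beta}.
\end{equation}

By Theorem \ref{t:known}(iii), a limit $\bC$ of pointed cones $\bC_k$ is pointed. Moreover, for large $k$ the link of $\bC_k$ is the geodesic network associated with a critical point of $L$ near $q^0$. By \eqref{e:loj} the densities of $\bC_k$ and $\bC$ agree. Compactness now gives (i).

\medskip
\emph{Step two: an inequality at each scale.} Let $\theta=\Theta_T(x)$. The following argument applies to $T$ at $x$ and to $T_k$ at $x_k$, with constants independent of $k$; we write it for $T$. For a suitable $\Lambda$, the function
\[
E(r)=e^{\Lambda r^2}\frac{\|T\|(\bB_r(x))}{\pi r^2}-\theta+r^2
\]
is positive and increasing. Given $\eps>0$, we can fix $r_0<\eps$ so that $E(8r_0)\le\eps$, both for $T$ and for all $T_k$ with $k$ large.

The minimizing cones of density $\theta$ are pointed and form a compact set. If $\eps$ is small, every $T_{x,r}$ with $r\leq r_0$ is close to one of them in $\bB_8$. By compactness, \eqref{e:loj} holds for the relevant networks with uniform constants. By Theorem \ref{t:known}(iii), the sheets of $T_{x,r}$ in $\bB_4\setminus\bB_{1/4}$ satisfy uniform $C^l$ bounds, for any $l$ fixed in advance.

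The rescaled metric differs from the Euclidean one by $O(r^2)$, and in the rest of this step we use Euclidean quantities. Let $\nu$ be the unit normal of the sheets, let $z$ be the position vector, and set
\[
s(r)=r+\|z\cdot\nu\|_{C^1(\bB_2\setminus\bB_{1/2})},\qquad \Delta(r)=E(4r)-E(r/4).
\]
The monotonicity formula bounds $r^2+\|z\cdot\nu\|^2_{L^2(\bB_4\setminus\bB_{1/4})}$ by $C\Delta(r)$. Fix $a<1/2$ so close to $1/2$ that $a(2+\beta)>1$. Interpolating with the $C^l$ bounds, for $l$ large, we obtain
\begin{equation}\label{e:interp}
s(r)\le C\Delta(r)^a .
\end{equation}

Let $A$ be the second fundamental form of a sheet. We have $\nabla(z\cdot\nu)=\pm A(z^\top)$, the length of $z^\top$ is bounded below, and the trace of $A$ is $O(r^2)$. Since the sheets are two-dimensional, $|A|\le Cs$. Each singular curve lies on two uniformly transversal sheets, so its tangent differs from the radial direction by at most $Cs$.

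The slice of $T_{x,r}$ by $\mathbb S^2$ therefore consists of arcs of geodesic curvature at most $Cs$, which join the points $q=q(r)$ where the singular curves meet the sphere. Each arc is $Cs$-close in $C^1$ to the geodesic with the same endpoints, and is longer than it by at most $Cs^2$. The conormals of the sheets along a singular curve have sum $O(r^2)$, and hence $|\nabla L(q)|\le Cs$. By \eqref{e:loj} the slice has length at most $2\pi\theta+Cs^{1+\beta}$. Comparing $T$ with the cone over the slice, we find
\begin{equation}\label{e:scale}
E(r)\le Cs(r)^{1+\beta}+Cr^2\le C\Delta(r)^{\sigma},\qquad \sigma=a(1+\beta)<1.
\end{equation}

\medskip
\emph{Step three: summation.} Set $r_j=2^{-j}r_0$ and $E_j=E(r_j)$. By \eqref{e:scale}, $E_{j+2}^{1/\sigma}\le C(E_{j-2}-E_{j+2})$. This recurrence implies $E_j\le Cj^{-\sigma/(1-\sigma)}$. By \eqref{e:interp} and H\"older's inequality, for $J\geq4$,
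\[
\sum_{J\le j<2J}s(r_j)\le CJ^{1-a}E_{J-2}^{\,a}\le CJ^{-\gamma},\qquad \gamma=\frac a{1-\sigma}-1 .
\]
Here $\gamma>0$, because $a+\sigma>1$. Summing over dyadic blocks, we get $\sum_{j\geq J}s(r_j)\le CJ^{-\gamma}$.

For $r\in[r_{j+1},r_j]$ the points $q(r)$ move by at most $Cs(r_j)$. The number of sheets joining two given singular curves does not depend on $r$. Hence, for $r,r'\le r_J$, corresponding sheets of $T_{x,r}$ and $T_{x,r'}$ in $\bB_2\setminus\bB_{1/2}$ are within distance $CJ^{-\gamma}$ of each other. This proves that the tangent cone is unique.

The same bound holds for $T_k$, and $(T_k)_{x_k,r_J}\to T_{x,r_J}$ for fixed $J$. Every subsequential limit of $(T_k)_{x_k,r_k}$ is a cone of density $\theta$. Letting $J\to\infty$, we see that this cone is $\bC$.
\end{proof}

\section{The linear problem}\label{s:linear}

Suppose that two minimizers $T$ and $T'$ are close to a third one, in a region where the latter has only regular and classical points. List the sheets with multiplicity. Order those which lie near a given sheet of the third current in the direction of its unit normal. This pairs the sheets of $T$ with those of $T'$. We let $\dist_K(T,T')$ be the supremum of the distances from the points of $K$ lying on a sheet of either current to the corresponding sheet of the other.

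After a smooth extension across its boundary, each sheet of $T'$ is the normal graph of a function $\varphi$ over the corresponding sheet of $T$. Along a singular curve the normals of the sheets span the normal plane, so $\varphi$ also controls the displacement of this curve. Thus $\sup|\varphi|$ and $\dist_K(T,T')$ are comparable, up to slight changes of the domain.

\begin{definition}
A \emph{Jacobi field} on a pointed cone is a family of harmonic functions $\varphi_{e,j}$ on $W_e\setminus\{0\}$, with $1\le j\le m_e$, which are $C^2$ up to the singular rays and satisfy the following condition. At each point of the ray of a face $F$ there is $X\in\R^3$ such that
\begin{equation}\label{e:bc}
\varphi_{e,j}=X\cdot\nu_e\quad\text{for all $e\subset F$ and all $j$},\qquad\sum_{e\subset F}\sum_j(\partial_\eta\varphi_{e,j})\,\nu_e=0 .
\end{equation}
Here $\eta$ is the outward conormal of $W_e$.
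\end{definition}

\begin{lemma}\label{l:lin}
Let $T_k$ and $T_k'$ be minimizers for metrics $g_k$ and $g_k'$ in an open set $U$. Assume that both metrics converge smoothly to the same limit, and that both currents converge to a minimizer $T_\infty$ with $\cS(T_\infty)\cap U=\emptyset$. Let $\lambda_k>0$ be such that, for every compact $K\subset U$,
\[
\dist_K(T_k,T_k')=O(\lambda_k),\qquad\|g_k-g_k'\|_{C^4(K)}=o(\lambda_k).
\]
Then a subsequence of the normalized graph functions $\varphi_k/\lambda_k$ converges locally in $C^2$, up to the singular curves, to a limit $\varphi$. If $\varphi\equiv0$, then $\dist_K(T_k,T_k')=o(\lambda_k)$ along this subsequence. If $T_\infty$ is a pointed cone and $U=\R^3\setminus\{0\}$ with the Euclidean metric, then $\varphi$ is a Jacobi field.
\end{lemma}

\begin{proof}
By Theorem \ref{t:known}(iii), $\varphi_k\to0$ smoothly. Interpolation gives $\|\varphi_k\|_{C^4}^2\le C\|\varphi_k\|_{C^0}^{3/2}=o(\lambda_k)$, where the first norm is taken on a smaller set. When we subtract the equations of the two currents, the terms which are quadratic in $\varphi_k$, or linear in $g_k-g_k'$, are therefore $o(\lambda_k)$ in the H\"older norms used below. We call these terms errors.

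Up to errors, $\varphi_k$ solves the Jacobi equation of each sheet of $T_k$. Consider a singular curve, with sheets numbered from $1$ to $p$ and unit normals $\nu_i$. Let $V\subset\R^p$ be the two-plane of the vectors $(\langle X,\nu_i\rangle)_i$; it varies smoothly along the curve.

The sheets of $T_k'$ have a common boundary, which is a normal graph $X$ over the curve. So the boundary values satisfy $\varphi_{k,i}=\langle X,\nu_i\rangle$ up to errors. The corresponding normals of $T_k'$ are $\nu_i-\nabla\varphi_{k,i}+d\nu_i(X^\top)$ up to errors. The normals of each current add up to zero. Hence $\sum_i(\partial_\eta\varphi_{k,i})\nu_i$ equals, up to errors, a term which is linear in $X$ and in the second fundamental forms.

Use Fermi coordinates on the sheets and an orthonormal frame of $\R^p$ adapted to $V$. We obtain Dirichlet conditions for $p-2$ components and Neumann conditions, with terms of order zero, for the other two. The principal part of the system at the boundary is the Laplacian on each component. Schauder estimates give $\|\varphi_k\|_{C^{2,\alpha}}=O(\lambda_k)$ on compact sets, and the assertions follow. On a cone the terms of order zero vanish, and the limiting conditions are \eqref{e:bc}.
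\end{proof}

\begin{lemma}\label{l:liouville}
Let $\bC$ be a pointed cone. For all but finitely many $\delta\in(0,1)$, the only Jacobi field with $|\varphi(z)|\le C|z|^\delta$ on all of $\bC\setminus\{0\}$ is $\varphi\equiv0$.
\end{lemma}

\begin{proof}
Consider the link of $\bC$, with the arc of $W_e$ repeated $m_e$ times. At each vertex, \eqref{e:bc} requires the vector of values to lie in a fixed two-plane and the vector of outward derivatives to be orthogonal to it. With these conditions the operator $-d^2/d\vartheta^2$ is self-adjoint and nonnegative, and its spectrum $\{\gamma_i^2\}$ is discrete. The $i$-th Fourier coefficient of $\varphi(r\,\cdot)$ is a combination of $r^{\gamma_i}$ and $r^{-\gamma_i}$, or of $1$ and $\log r$ if $\gamma_i=0$. If $\delta\neq\gamma_i$, such a combination is bounded by $Cr^\delta$ on $(0,\infty)$ only when it vanishes.
\end{proof}

\section{Persistent singularities}\label{s:persist}

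Fix a closed oriented three-manifold $M$ and a class in $H_2(M;\Z_p)$. A cycle of least mass in this class for a metric $g$ is called a \emph{$g$-minimizer}. The set $\cS$ of a $g$-minimizer is finite, by \cite[Theorem 1.3]{DLHMSS}.

\begin{assumption}\label{a:persist}
$T$ is a $g$-minimizer, $\cS(T)=\{x_1,\dots,x_I\}$ is not empty, and the following hold.
\begin{itemize}
\item[(a)] All $g$-minimizers have the same mass measure.
\item[(b)] There is a smooth function $\psi\geq0$ such that every cycle $T'$ in the class satisfies
\[
\mass(T')\geq\mass(T)+\int\psi\,d\|T'\| .
\]
Near each point of $\reg(T)$, $\psi$ is bounded below by a positive multiple of $\dist^2(\cdot,\spt(T))$.
\item[(c)] For every $\eps>0$ and every metric $g'$ sufficiently close to $g$, there are a $g'$-minimizer $T'$ and points $x_i'\in\bB_\eps(x_i)$ with $\Theta_{T'}(x_i')=\Theta_T(x_i)$ for all $i$.
\end{itemize}
\end{assumption}

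\begin{theorem}\label{t:persist}
Assumption \ref{a:persist} is never satisfied.
\end{theorem}

We argue by contradiction. Masses and mass measures refer to $g$ unless we indicate another metric. We fix normal coordinates at each $x_i$ and let $\bC_i$ be the tangent cone there.

\subsection{The perturbed metrics}
Let $c_e$ be the numbers which Proposition \ref{p:soft} provides for $\bC_1$. By part (i) of that proposition, there are real numbers $b_e$ with
\[
\sum_eb_e\nu_e=0,\qquad\sum_eb_ec_e=-1 .
\]
For each $e$ take a ball of radius less than $1/4$, centered at a unit vector of $W_e$, which meets no other wedge. Choose a smooth function $\chi_e$ supported in it with $\int\chi_e\,d\|\bC_1\|=1$, and set $f_e(z)=\chi_e(z)\,\nu_e\cdot z$.

Fix a sequence $\rho_k\downarrow0$. Since $T_{x_1,\rho_k}\to\bC_1$, for each constant vector $Z$ we have
\[
\rho_k^{-1}\int\big\langle\nabla(f_e(\cdot/\rho_k)),\nu\big\rangle\langle Z,\nu\rangle\,d\|T\|\longrightarrow Z\cdot\nu_e .
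\]
The vectors $\nu_e$ span $\R^3$. We can therefore choose $b_{e,k}\to b_e$ so that, for large $k$, the function $f_k(z)=\sum_eb_{e,k}f_e(z/\rho_k)$ satisfies
\begin{equation}\label{e:orth}
\int\langle\nabla f_k,\nu\rangle\langle Z,\nu\rangle\,d\|T\|=0\qquad\text{for all }Z\in\R^3 .
\end{equation}

Let $g_k=(1+t_kf_k)g$. By (c) we can take $0<t_k\le\rho_k^k$ so small that there is a $g_k$-minimizer $T_k$ with the following property: for each $i$ it has a point of density $\Theta_T(x_i)$, whose coordinate vector $Z_{i,k}$ satisfies $|Z_{i,k}|\le\rho_k^2$. Then $g_k\to g$ smoothly, and $T_k\to T$ by (a). As the currents are two-dimensional,
\begin{equation}\label{e:conformal}
\mass_{g_k}(T')=\mass(T')+t_k\int f_k\,d\|T'\|\qquad\text{for every }T'.
\end{equation}
The main estimate concerns the quantity
\[
J_k=\int f_k\,d\|T_k\|-\int f_k\,d\|T\| .
\]

\begin{proposition}\label{p:stiff}
There is a constant $C_*$ such that $|J_k|\le C_*t_k\rho_k^2$ for all large $k$.
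\end{proposition}

\subsection{Proof of Theorem \ref{t:persist}}
Since $\mass(T_k)\geq\mass(T)$, identity \eqref{e:conformal} and Proposition \ref{p:stiff} give
\begin{equation}\label{e:lower}
\mass_{g_k}(T_k)\geq\mass_{g_k}(T)+t_kJ_k\geq\mass_{g_k}(T)-C_*t_k^2\rho_k^2 .
\end{equation}
Set $K=C_*+2$ and let $Y$ be the vector field of Proposition \ref{p:soft} with $\eps=K^{-2}$. For small $s$, the map $\Phi_{k,s}(z)=z+s\rho_kY(z/\rho_k)$ extends to a diffeomorphism of $M$ isotopic to the identity. By \eqref{e:conformal} we can write
\[
\mass_{g_k}((\Phi_{k,s})_\sharp T)-\mass_{g_k}(T)=\rho_k^2\big(A_k(s)+t_kB_k(s)\big),
\]
where $\rho_k^2A_k$ is the change of $g$-mass and $\rho_k^2B_k$ is the change of the integral of $f_k$.

The varifolds $T_{x_1,\rho_k}$ converge to $\bC_1$. Hence $A_k$ and $B_k$ converge smoothly, near $s=0$, to the corresponding functions for $\bC_1$. We have $A_k'(0)=0$ because $T$ is stationary, and $\lim A_k''(0)\le K^{-2}$ by the choice of $Y$. On $\spt(\bC_1)$ we have $f_e=0$ and $\nabla f_e=\chi_e\nu_e$, so
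\[
\lim_{k\to\infty}B_k'(0)=\sum_eb_e\int\chi_e\,\nu_e\cdot Y\,d\|\bC_1\|=\sum_eb_ec_e=-1 .
\]
Taking $s=Kt_k$ we obtain
\[
\mass_{g_k}((\Phi_{k,s})_\sharp T)\le\mass_{g_k}(T)+t_k^2\rho_k^2\big(\tfrac12-K+o(1)\big).
\]
For large $k$ this is smaller than the right hand side of \eqref{e:lower}. This contradicts the minimality of $T_k$. \qed

\subsection{Proof of Proposition \ref{p:stiff}}
Choose $\delta\in(0,1)$ such that Lemma \ref{l:liouville} holds for every $\bC_i$. Near $x_i$, let $T_{i,k}$ be the translate of $T_k$ by $-Z_{i,k}$. It is a minimizer for the translated metric.

By Proposition \ref{p:uniform}, there is $r_0>0$ such that, for large $k$, the rescalings of $T$ and $T_{i,k}$ about the origin are close to $\bC_i$ at \emph{every} scale $r\le r_0$. This is where the persistence of the density is used. We may thus define
\[
D_{i,k}(r)=\dist_{\bB_{2r}\setminus\bB_{r/2}}(T,T_{i,k}),\qquad0<r\le r_0,
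\]
and we have $D_{i,k}(r)\le Cr$. With $K_0=M\setminus\bigcup_i\bB_{r_0}(x_i)$, the number
\[
N_k=\dist_{K_0}(T,T_k)+\sum_i\Big(|Z_{i,k}|+\sup_{r\le r_0}r^{-\delta}D_{i,k}(r)\Big)
\]
is finite. We abbreviate $\rho=\rho_k$ and $t=t_k$.

\medskip
\emph{Step one: $J_k$ in terms of $N_k$.} On the support of $f_k$, the sheets of $T_k$ are graphs over those of $T$ of functions
\[
\varphi_k=\langle Z_{1,k},\nu\rangle+O\big(D_{1,k}(\rho)+|Z_{1,k}|^2/\rho\big).
\]
The rescaled functions $\rho^{-1}\varphi_k(\rho\,\cdot)$ tend to zero smoothly, and they are bounded by $C\mu_k$, where $\mu_k=\min\{1,N_k/\rho\}$. By interpolation, the squares of their $C^1$ norms are at most $C\mu_k^{3/2}$. The sheets of $T$ are minimal, so a Taylor expansion gives
\[
J_k=\int\langle\nabla f_k,\nu\rangle\,\varphi_k+O(\rho^2\mu_k^{3/2}),
\]
where the integral runs over the sheets of $T$ listed with multiplicity. By \eqref{e:orth}, the term $\langle Z_{1,k},\nu\rangle$ does not contribute. Since $|\nabla f_k|\le C/\rho$ and $|Z_{1,k}|\le\rho\mu_k$, we conclude that
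\begin{equation}\label{e:J}
|J_k|\le C\rho^{1+\delta}N_k+C\rho^2\mu_k^{3/2}\le C\rho N_k .
\end{equation}
It now suffices to prove
\begin{equation}\label{e:N}
N_k\le Ct\rho^{1-\delta}.
\end{equation}
Indeed \eqref{e:N} gives $\mu_k^{3/2}\le C(t\rho^{-\delta})^{3/2}\le Ct$, because $t\le\rho^k$. The first inequality in \eqref{e:J} then proves the proposition. Suppose therefore that $t\rho^{1-\delta}=o(N_k)$ along a subsequence.

\medskip
\emph{Step two: away from the exceptional points.} The inequality $\mass_{g_k}(T_k)\le\mass_{g_k}(T)$ reads $\mass(T_k)-\mass(T)\le-tJ_k$. By (b) and \eqref{e:J},
\begin{equation}\label{e:psi}
\int\psi\,d\|T_k\|\le Ct\rho N_k=o(N_k^2).
\end{equation}
On each compact set $K\subset M\setminus\cS(T)$ we have $\dist_K(T,T_k)=O(N_k)$, and $g_k=g$ for large $k$. Apply Lemma \ref{l:lin} with $\lambda_k=N_k$. By \eqref{e:psi} the limit function vanishes on $\reg(T)$. Hence, along a further subsequence, $\dist_K(T,T_k)=o(N_k)$ for every such $K$.

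Fix a small $r>0$ and a regular point $z$ of $T$ at distance $r$ from $x_i$. Near $z$, the sheets of $T_k$ are within $o(N_k)$ of those of $T$, while their translates by $-Z_{i,k}$ are within $r^\delta N_k$. Thus
\[
|\langle Z_{i,k},\nu(z)\rangle|\le Cr^\delta N_k+o(N_k).
\]
The normals of $\bC_i$ span $\R^3$. Using three suitable points $z$ we find $\limsup_k|Z_{i,k}|/N_k\le Cr^\delta$, with $C$ independent of $r$. So $Z_{i,k}=o(N_k)$. It follows that $D_{i,k}(r)=o(N_k)$, uniformly for $r$ in compact subsets of $(0,r_0]$.

\medskip
\emph{Step three: near the exceptional points.} By Step two and the definition of $N_k$, after passing to a subsequence there are an index $i$ and radii $r_k\to0$ with
\begin{equation}\label{e:nontrivial}
D_{i,k}(r_k)\geq(2I)^{-1}r_k^\delta N_k .
\end{equation}
Rescale $T$ and $T_{i,k}$ by $r_k$, and set $\lambda_k=r_k^{\delta-1}N_k$. By Proposition \ref{p:uniform}, both sequences converge to $\bC_i$. Their distance on $\bB_{2R}\setminus\bB_{R/2}$ is at most $C\lambda_kR^\delta$ for all $R\le r_0/r_k$.

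On a compact subset of $\R^3\setminus\{0\}$, the two rescaled metrics differ by two terms. The translation contributes $O(|Z_{i,k}|)=O(N_k)=o(\lambda_k)$ in $C^4$. The conformal factor contributes only if $i=1$ and $r_k$ is comparable to $\rho$, because $|Z_{1,k}|\le\rho^2$. In that case its contribution is $O(t)=o(\rho^{\delta-1}N_k)=o(\lambda_k)$.

Lemma \ref{l:lin} thus produces a Jacobi field $\varphi$ on $\bC_i$ with $|\varphi(z)|\le C|z|^\delta$. By \eqref{e:nontrivial} it is not identically zero. This contradicts Lemma \ref{l:liouville} and proves \eqref{e:N}. \qed

\section{Proofs of the structure theorems}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:triple}}
Let $E$ be a compact subset of $\cS(T)\setminus\cQ(T)$. We claim that there are $\eta,r_0>0$ such that, for $x\in E$ and $r<r_0$, the varifold of $T_{x,r}$ has distance at least $\eta$ in $\bB_1$ from every cone with $m-2$ directions of invariance.

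Otherwise there are $x_k\in E$ and $r_k\to0$ such that $T_{x_k,r_k}$ converges in $\bB_1$ to a minimizer whose varifold is such a cone. This varifold coincides with that of a tangent cone to the limit at $0$. It is therefore induced by $\bC\times\R^{m-2}$, for a two-dimensional minimizing cone $\bC$ in $\R^3$.

If $\bC$ is flat or a book, Theorem \ref{t:known}(iii) gives $x_k\notin\cS(T)$ for large $k$, which is false. If $\bC$ is pointed, Proposition \ref{p:faces} shows that the limit has classical points of order at least four in $\bB_1$. By Theorem \ref{t:known}(iii), $T$ has classical points of order at least four in $\bB_{r_k}(x_k)$ for large $k$. This is impossible, as $E$ has positive distance from $\cQ(T)$.

The claim is proved. For $m=2$ it forces $E=\emptyset$, since tangent cones exist. For $m\geq3$ the theorem follows from the result of Naber and Valtorta with $j=m-3$. \qed

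\subsection{Proof of Theorem \ref{t:unique}}
Uniqueness is Proposition \ref{p:uniform}(ii) for a constant sequence. The description of the cone and the count of its faces are Propositions \ref{p:polytope} and \ref{p:faces}. By Theorem \ref{t:known}(iii), at every small scale there is exactly one singular curve near each ray of the cone. As the scale tends to zero, the tangents of this curve converge to the direction of the ray. So the curve is of class $C^1$ up to $x$. \qed

\subsection{Proof of Theorem \ref{t:generic}}
The group $H_2(M;\Z_p)$ is finite, so we may fix a class. Let $\mathcal G$ be the set of metrics all of whose minimizers have $\cS=\emptyset$. Limits of $g_k$-minimizers are $g$-minimizers when $g_k\to g$. Hence $\mathcal G$ is open, by Theorem \ref{t:known}(iii). Suppose that some nonempty open set $\mathcal U$ of metrics is disjoint from $\mathcal G$. We will find a metric which satisfies Assumption \ref{a:persist}, against Theorem \ref{t:persist}.

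\medskip
\emph{Step one: condition (a).} Let $\mathcal R$ be the set of metrics all of whose minimizers have the same mass measure. We show that $\mathcal R$ is dense. Fix $g$ and consider the metrics $hg$, where $h$ is smooth and positive. The least mass for $hg$ is the minimum of $\int h\,d\|T\|_g$ over the class, which is a concave function of $h$.

Given $\phi\in C^\infty(M)$ and $n\geq1$, consider the set of those $h$ for which the values $\int\phi\,d\|T\|_g$, over all $hg$-minimizers $T$, have oscillation less than $1/n$. This set is open, by compactness. It is also dense: along each line $h+t\phi$ the least mass is differentiable for almost every $t$, and at such $t$ all these values equal the derivative. Let $n$ vary, and let $\phi$ range over a countable family which is dense in $C^0(M)$. By Baire's theorem, $hg\in\mathcal R$ for a dense set of $h$.

\medskip
\emph{Step two: condition (b).} After shrinking $\mathcal U$, the monotonicity formula bounds the densities of all minimizers for metrics in $\mathcal U$. By Proposition \ref{p:uniform}(i), the densities at exceptional points belong to a finite set $\theta_1>\dots>\theta_L$. For $g\in\mathcal R\cap\mathcal U$, let $\mathbf n(g)\in\mathbb N^L$ list the number of points of each of these densities. Choose $g\in\mathcal R\cap\mathcal U$ for which $\mathbf n(g)$ is least in the lexicographic order, and let $T$ be a $g$-minimizer. Since $g\notin\mathcal G$, the set $\cS(T)=\{x_1,\dots,x_I\}$ is not empty.

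Cover $\reg(T)$ by countably many balls, in each of which $\spt(T)$ is the zero set of a smooth function $h_j$ with nonvanishing gradient. Let $\chi_j\geq0$ be cut-off functions supported in these balls, whose positivity sets cover $\reg(T)$. Set $\psi_0=\sum_j\eps_j\chi_jh_j^2$, with $\eps_j>0$ so small that $\psi_0$ is smooth and $(1+\psi_0)g\in\mathcal U$.

The function $\psi_0$ is nonnegative and vanishes on $\spt(T)$. Hence $T$ is a minimizer for $(1+\psi_0)g$, and every minimizer for this metric is a $g$-minimizer. We replace $g$ by $(1+\psi_0)g$. This preserves (a) and $\mathbf n(g)$, and (b) holds with $\psi=\psi_0/(1+\psi_0)$.

\medskip
\emph{Step three: condition (c).} Fix a small $\eps>0$, let $g'$ be sufficiently close to $g$, and let $T'$ be a $g'$-minimizer. By (a), $T'$ is close to $T$. By Theorem \ref{t:known}(iii), $\cS(T')$ is contained in the balls $\bB_{\eps/2}(x_i)$. The density is upper semicontinuous and takes finitely many values at exceptional points. So the points of $\cS(T')$ near $x_i$ have density at most $\Theta_T(x_i)$. By Proposition \ref{p:uniform}(ii), a point with equal density is the only point of $\cS(T')$ near $x_i$. We say that $x_i$ is \emph{lost} if there is no point with equal density near it.

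Suppose that $g'\in\mathcal R$ and that some points are lost. Let $\theta_l$ be the largest of their densities. The first $l-1$ entries of $\mathbf n(g')$ and $\mathbf n(g)$ agree, while the $l$-th entry of $\mathbf n(g')$ is smaller. This contradicts the choice of $g$. Hence no point is lost when $g'\in\mathcal R$.

A general $g'$ near $g$ is a limit of metrics in $\mathcal R$. A subsequence of their minimizers converges to a $g'$-minimizer. By upper semicontinuity it has a point of density at least $\Theta_T(x_i)$ in each $\bB_\eps(x_i)$, and by the previous upper bound the two densities are equal. This is (c).

\medskip
We conclude that $\mathcal G$ is dense. For a metric in $\mathcal G$ the singular set of a minimizer is compact and consists of classical points, so it is a compact one-dimensional manifold. This manifold and the adjacent sheets are smooth by \cite{Krummel}, and distinct sheets meet transversally by the Hopf lemma. \qed

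\begin{thebibliography}{99}

\bibitem{CLW} A. Carlotto, Y. Li and Z. Wang, \emph{Non-persistence of strongly isolated singularities, and geometric applications}, arXiv:2411.12677.

\bibitem{DLHMSS} C. De Lellis, J. Hirsch, A. Marchese, L. Spolaor and S. Stuvard, \emph{Area minimizing hypersurfaces modulo $p$: a geometric free-boundary problem}, J. Funct. Anal. 290 (2026), 111442.

\bibitem{even} C. De Lellis, J. Hirsch, A. Marchese, L. Spolaor and S. Stuvard, \emph{Fine structure of the singular set of area minimizing hypersurfaces modulo $p$}, arXiv:2201.10204.

\bibitem{DLHMS} C. De Lellis, J. Hirsch, A. Marchese and S. Stuvard, \emph{Regularity of area minimizing currents mod $p$}, Geom. Funct. Anal. 30 (2020), 1224--1336.

\bibitem{DLMS} C. De Lellis, P. Minter and A. Skorobogatova, \emph{Fine structure of singularities in area-minimizing currents mod$(q)$}, arXiv:2403.15889.

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck, \emph{Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978), 86--119.

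\bibitem{Krummel} B. Krummel, \emph{Regularity of minimal hypersurfaces with a common free boundary}, Calc. Var. Partial Differential Equations 51 (2014), 525--537.

\bibitem{LM} G. Lawlor and F. Morgan, \emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms}, Pacific J. Math. 166 (1994), 55--83.

\bibitem{LW} Y. Li and Z. Wang, \emph{Generic regularity of minimal hypersurfaces in dimension 8}, arXiv:2012.05401.

\bibitem{MS} P. Minter and S. Stanbury, \emph{Area minimising hypersurfaces mod $p$ do not admit immersed branch points}, arXiv:2603.03100.

\bibitem{MW} P. Minter and N. Wickramasekera, \emph{A structure theory for stable codimension 1 integral varifolds with applications to area minimising hypersurfaces mod $p$}, J. Amer. Math. Soc. 37 (2024), 861--927.

\bibitem{NV} A. Naber and D. Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. 22 (2020), 3305--3382.

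\bibitem{Simon83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.

\bibitem{Simon93} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.

\bibitem{Sko} A. Skorobogatova, \emph{Rectifiability of flat singular points for area-minimizing mod$(2Q)$ hypercurrents}, Int. Math. Res. Not. (2024).

\bibitem{Smale} N. Smale, \emph{Generic regularity of homologically area minimizing hypersurfaces in eight dimensional manifolds}, Comm. Anal. Geom. 1 (1993), 217--228.

\bibitem{Smilansky} Z. Smilansky, \emph{Decomposability of polytopes and polyhedra}, Geom. Dedicata 24 (1987), 29--49.

\bibitem{Taylor} J. E. Taylor, \emph{Regularity of the singular sets of two-dimensional area-minimizing flat chains modulo 3 in $\R^3$}, Invent. Math. 22 (1973), 119--159.

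\bibitem{Wang} Z. Wang, \emph{Deformations of singular minimal hypersurfaces I, isolated singularities}, arXiv:2011.00548.

\bibitem{White} B. White, \emph{A regularity theorem for minimizing hypersurfaces modulo $p$}, Proc. Sympos. Pure Math. 44 (1986), 413--427.

\end{thebibliography}

\end{document}
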